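\documentclass[11pt,twoside]{article}
\usepackage{amssymb,amsmath,amsfonts,theorem}

\theoremstyle{plain} \theorembodyfont{\itshape}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theorembodyfont{\rmfamily}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\A{{\mathcal A}}
\def\eps{{\epsilon}}
\def\pf{\noindent{\scshape Proof. }}
\def\qed{\hfill$\Box$\medskip}

\title{\textbf{The realization of analytic symplectic germs as Poincar\'e maps of closed geodesics}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the inverse problem for the Poincar\'e map of a closed geodesic on a real analytic surface. Every germ of analytic area-preserving diffeomorphism of the plane is analytically conjugate to such a map, for an analytic metric of positive curvature on an annulus. The same holds for unfoldings.

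Earlier results concern finite jets, or smooth metrics and maps close to the identity. We impose no condition on the multipliers. The germ is first realized on an abstract manifold obtained by gluing. The metric then appears as the remainder in a nonlinear division problem.

It follows that every analytic Reeb flow in dimension 3 is a Riemannian geodesic flow near each of its closed orbits. Together with an example of Berger, the theorem gives a negative answer to Birkhoff's stability question for geodesics and for planar potentials which are analytic near the orbit.

We also prove that the realization theorem is false on manifolds of dimension at least 4.
\end{abstract}

\section{Introduction}

The dynamics near a closed geodesic of a Riemannian manifold of dimension $n+1$ is described by its Poincar\'e map
$$f:(\R^{2n},0)\rightarrow(\R^{2n},0),$$
a germ of symplectic diffeomorphism which is well defined up to conjugacy. Klingenberg and Takens \cite{KT} showed that any finite jet of $f$ can be perturbed freely by perturbing the metric. A version for analytic hypersurfaces of Euclidean space was given by Clarke \cite{Cl1}. These results transfer to geodesics the generic properties which can be read on a jet.

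Realizing a whole map is a different matter. In the smooth category, Clarke \cite{Cl2} recently proved that every symplectic embedding of a planar disk which is close enough to the identity is realized by a return map of a nearly round metric on the sphere (see also \cite{PL}). The metrics obtained are $C^\infty$. In the analytic category one knows how to include a symplectic map in a periodic Hamiltonian flow (see for instance \cite{KP}), but the Hamiltonian is then an arbitrary function of position and momentum. Particular integrable dynamics have been prescribed for analytic metrics on the torus by Corsi and Kaloshin \cite{CK}, and at the formal level for billiards by Treschev \cite{T}.

To our knowledge, the question of which analytic germs are Poincar\'e maps of analytic metrics has remained open. Finite jets cannot decide it. They do not determine whether the Birkhoff normal form converges, nor whether an elliptic point without twist is stable. Generic divergence of the normal form was proved by Krikorian \cite{Kr}, and an unstable elliptic point was constructed by Berger \cite{Be} in answer to a question of Birkhoff \cite[p.~227]{Bi}. Both results are about general area-preserving maps.

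We show that on surfaces there is no restriction: all germs and all unfoldings are realized (Theorem~\ref{thm:main}). Moreover, if the germ has the same $k$-jet as the Poincar\'e map of a given metric, the new metric can be taken with the same $(k+1)$-jet along the geodesic. The statement is local. The metric is defined on an annulus around the geodesic, and we do not claim that it extends analytically to a closed surface.

The difficulty is convergence. The metric depends on position only, so it acts on the momentum through an integral along the orbit, and correcting the jets one at a time gives no control of the resulting series. We avoid this integral altogether. We first glue a flow box to itself by means of $f$ and recognize the abstract manifold so obtained as the phase space of a periodic Hamiltonian. We then look for a periodic change of coordinates which makes this Hamiltonian Riemannian. In the resulting Hamilton--Jacobi equation the transverse derivative is multiplied by the momentum, which vanishes on the orbit, so the Cauchy--Kovalevskaya theorem does not apply. However, we can divide by the momentum. The remainder is a function of position alone, and we take it as the unknown metric. No small divisors occur.

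Obtaining convergent normal forms for dynamical systems from an analogue of the Weierstrass theorems is in the spirit of Loray \cite{L}. Our estimates use a variant of the weighted norms of Nagumo, as in Walter's proof of the Cauchy--Kovalevskaya theorem \cite{Wl}.

On a surface, both the metric and the germ depend on two variables. In higher dimension they depend on $n+1$ and $2n$ variables, but the conjugacy also depends on $2n$ variables and could make up the difference. We prove that it does not when $n\geq3$ (Theorem~\ref{thm:obstruction}). The proof is a count in the tradition of Vitushkin and Warren \cite{Wr}. We do not settle the case $n=2$.

Section~\ref{sect:prelim} fixes the notation and derives the equation to be solved. The two steps of the realization occupy Sections~\ref{sect:ham} and~\ref{sect:riem}. Section~\ref{sect:high} treats higher dimensions. Section~\ref{sect:ex} gives applications to Reeb flows, convex surfaces and potentials.

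\section{Preliminaries}\label{sect:prelim}

\subsection{Notations}

\begin{itemize}
\item Analytic means real analytic, and $\T=\R/\Z$.
\item $O_k$ denotes a function vanishing to order at least $k$ at the origin of the phase variables. It may depend on $t$.
\item A \emph{family} is a germ $f_\nu(z)$, analytic at $(z,\nu)=(0,0)\in\R^2\times\R^l$, which preserves the area form in $z$ and satisfies $f_0(0)=0$. The origin need not be fixed for $\nu\neq0$. A single germ is the case $l=0$.
\item \emph{Conjugate} always means conjugate by a germ of analytic symplectic diffeomorphism, depending analytically on $\nu$.
\item A \emph{Hamiltonian} is an analytic function $H(t,X,P)$ near the circle $\T\times\{0\}\subset\T\times\R^2$. Its \emph{return map} is the map from $t=0$ to $t=1$ of the system $\dot X=H_P$, $\dot P=-H_X$. The trajectories are the kernel lines of $d(P\,dX-H\,dt)$.
\end{itemize}

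\subsection{The Poincar\'e map of a closed geodesic}

In Fermi coordinates along a two-sided closed geodesic of length $1$, an analytic metric on a surface has the form
\begin{equation}
g=dx^2+G(t,x)^2dt^2,\qquad (t,x)\in\T\times(-r,r),\label{metric}
\end{equation}
with
\begin{equation}
G(t,x)=1-\tfrac12K(t)x^2+O(x^3).\label{fermi}
\end{equation}
Here $K(t)$ is the Gaussian curvature along the geodesic $x=0$. For any positive $G$, the unit covectors with positive $dt$-component have coordinates $(t,x,p)$ in which the Liouville form is
\begin{equation}
\lambda_G=p\,dx-H_G\,dt,\qquad H_G=-G(t,x)\sqrt{1-p^2}.\label{HG}
\end{equation}
The geodesic flow is the Reeb flow of $\lambda_G$. Hence the Poincar\'e map of $g$ is the return map of $H_G$.

\begin{definition}
A Hamiltonian is \emph{prepared} if
\begin{equation}
H=-1+\tfrac12P^2+\beta(t)XP+\tfrac12c(t)X^2+O_3.\label{prepared}
\end{equation}
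Its \emph{curvature} is the function $c-\beta^2-\dot\beta$.
\end{definition}

Under \eqref{fermi}, the Hamiltonian $H_G$ is prepared, with $\beta=0$ and $c=K$.

\subsection{The Hamilton--Jacobi equation}

Let $u(t,x,P)$ be analytic near $\T\times\{0\}$, with $1+u_{xP}\neq0$. The relations
\begin{equation}
X=x+u_P(t,x,P),\qquad p=P+u_x(t,x,P)\label{change}
\end{equation}
define a change of coordinates $(t,X,P)\mapsto(t,x,p)$, and
$$p\,dx-P\,dX=d(u-Pu_P)-u_t\,dt.$$
Therefore $\lambda_G$ and $P\,dX-H\,dt$ differ by an exact form as soon as
\begin{equation}
u_t-G(t,x)\sqrt{1-(P+u_x)^2}=H(t,x+u_P,P).\label{HJ}
\end{equation}
In that case \eqref{change} sends trajectories of $H$ to trajectories of $H_G$. Since it is periodic in $t$ and preserves area on each slice, its restriction to $t=0$ conjugates the two return maps.

\section{The Hamiltonian realization}\label{sect:ham}

The existence of an analytic suspension is classical. We include the proof because we need parameters, control of jets and the prepared form.

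\begin{theorem}\label{thm:ham}
\begin{description}
\item{(i)} Every family $f_\nu$ is conjugate to the family of return maps of an analytic family of Hamiltonians $H_\nu$, where $H_0$ is prepared and has positive curvature.
\item{(ii)} Let $G_*$ satisfy \eqref{fermi}, and let $f_*$ be the return map of $H_{G_*}$. Let $f=f_*+O_{k+1}$ be an analytic area-preserving germ, with $k\geq1$. Then $f$ is conjugate, by a map $id+O_{k+1}$, to the return map of a Hamiltonian $H=H_{G_*}+O_{k+2}$.
\end{description}
\end{theorem}

We use the following consequence of Cartan's Theorem B, which holds on real analytic manifolds by \cite{Ca} and \cite{G}. If $\Gamma$ is a closed analytic submanifold of an analytic manifold $M$, with ideal sheaf $\mathcal I$, then every section of $\mathcal O_M/\mathcal I^{k+1}$ comes from an analytic function on $M$. In other words, analytic $k$-jets along $\Gamma$ extend.

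\medskip
\pf (i) Glue the two ends of a thin neighborhood of $[0,1]\times\{0\}$ in $\R\times\R^2\times\R^l$ by
\begin{equation}
(t+1,z,\nu)\sim(t,f_\nu(z),\nu).\label{glue}
\end{equation}
This gives a germ of analytic manifold $M$ along the circle $\Gamma=\{z=0,\nu=0\}$. It carries the functions $t\in\T$ and $\nu$, and the vector field $\partial/\partial t$, whose return map is $f_\nu$. Each slice on which $(t,\nu)$ is constant has an area form, and the flow preserves these forms.

The tangent planes to the slices form an oriented plane bundle over $\Gamma$, which is analytically trivial. Extending the $1$-jets given by a positive trivialization, we get analytic functions $X,Y$ vanishing on $\Gamma$ such that $(t,X,Y,\nu)$ are coordinates near $\Gamma$. The area form is $\rho\,dX\wedge dY$ with $\rho>0$. We replace $Y$ by
\begin{equation}
P=\int_0^Y\rho(t,X,y,\nu)\,dy.\label{darboux}
\end{equation}
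The flow now preserves $dX\wedge dP$ from slice to slice. It is thus given by a unique analytic Hamiltonian $H_\nu$ with $H_\nu(t,0,0)=-1$. As $\Gamma$ is a trajectory, $H_0=-1+O_2$.

It remains to prepare $H_0$. For a positive integer $m$, the flow $R_t$ of $\pi m(X^2+P^2)$ is $1$-periodic. Using $R_t$ as a change of coordinates replaces $H_\nu$ by $\pi m(X^2+P^2)+H_\nu\circ R_t^{-1}$. For $\nu=0$, write the new quadratic part as $\frac12aP^2+bXP+\frac12eX^2$. Then
$$a=2\pi m+O(1),\qquad e=2\pi m+O(1),\qquad b=O(1),$$
and the derivatives of order $j=1,2$ of these functions are $O(m^j)$. For large $m$ we may substitute $(\sqrt a\,X,P/\sqrt a)$ for $(X,P)$. The Hamiltonian takes the form \eqref{prepared} with
$$\beta=b-\frac{\dot a}{2a},\qquad c=ae.$$
Since $\beta=O(1)$ and $\dot\beta=O(m)$, the curvature is $4\pi^2m^2+O(m)$. It is positive for large $m$.

(ii) Let $\varphi_t$ be the flow of $H_{G_*}$ from time $0$ to time $t$. We have
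$$\varphi_{t+1}=\varphi_t\circ f_*=\varphi_t\circ f+O_{k+1}.$$
So the $k$-jets of the two components of $\varphi_t(z)$ are compatible with \eqref{glue}, and we choose $(X,Y)$ with these jets. Then $\rho=1+O_k$, and \eqref{darboux} gives $(X,P)=\varphi_t(z)+O_{k+1}$. The vector fields of $H$ and $H_{G_*}$ therefore differ by $O_{k+1}$, and the Hamiltonians by $O_{k+2}$. At $t=0$ the change of coordinates is $id+O_{k+1}$. \qed

\section{The Riemannian realization}\label{sect:riem}

We now come to the main result.

\begin{theorem}\label{thm:main}
\begin{description}
\item{(i)} Let $f$ be a germ of analytic area-preserving diffeomorphism of $(\R^2,0)$. There exists an analytic metric of positive curvature on an annulus $\T\times(-r,r)$ for which $x=0$ is a closed geodesic whose Poincar\'e map is conjugate to $f$.
\item{(ii)} More generally, every family $f_\nu$ is conjugate to the family of return maps of an analytic family $g_\nu$ of metrics \eqref{metric}, where $g_0$ is as in (i).
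\item{(iii)} Let $G_*$, $f_*$ and $f=f_*+O_{k+1}$ be as in Theorem~\ref{thm:ham}(ii). There exists an analytic function $G=G_*+O(x^{k+2})$ such that the Poincar\'e map of \eqref{metric} is conjugate to $f$ by a map $id+O_{k+1}$.
\end{description}
\end{theorem}

By Section~\ref{sect:ham} we only need to solve \eqref{HJ} for a prepared Hamiltonian.

\begin{proposition}\label{prop:HJ}
Let $H_\nu$ be an analytic family of Hamiltonians with $H_0$ prepared. Then \eqref{HJ} has a solution $(u,G)$, analytic near $\T\times\{0\}$ and in $\nu$, such that
$$u(t,0,P)=0,\qquad |u_{xP}(t,0,0)|<1,\qquad G>0.$$
For $\nu=0$ we have $u=O_2$, and $G$ satisfies \eqref{fermi} with $K$ equal to the curvature of $H_0$. If moreover $H_0=H_{G_*}+O_{k+2}$ with $k\geq1$, then $u=O_{k+2}$ and $G=G_*+O(x^{k+2})$ for $\nu=0$.
\end{proposition}

The proof requires a space in which an integration in one variable compensates for a derivative in the others, and in which division by the momentum is bounded. For $\sigma>0$ we consider the truncated cone
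$$\Omega=\{(t,\xi,\eta)\in\C/\Z\times\C^2:\ |\xi|<1,\ d(t,\xi,\eta)>0\},$$
where
$$d(t,\xi,\eta)=2-|\xi|-\max\left(|{\rm Im}\,t|/\sigma,\,|\eta|\right).$$
Because of the truncation, every slice in the variable $\eta$ is a disk of radius greater than $1$. Let $\A$ be the Banach space of holomorphic functions on $\Omega$ with finite norm
$$\|w\|=\sup_\Omega|w|+\sup_\Omega\,d^{1/2}\left(\sigma|w_t|+|w_\eta|\right).$$
By the Leibniz rule it is a Banach algebra. We denote by $\A_0$ the closed subspace of functions independent of $\eta$, and we put
$$Iw(t,\xi,\eta)=\int_0^\xi w(t,\xi',\eta)\,d\xi'.$$

\begin{lemma}\label{lem:space}
\begin{description}
\item{(i)} The operators $\partial_tI$ and $\partial_\eta I$ are bounded on $\A$.
\item{(ii)} The map $(w,\gamma)\mapsto\eta w-\gamma$ is an isomorphism from $\A\times\A_0$ onto $\A$.
\end{description}
\end{lemma}

\pf (i) Let $\|w\|\leq1$, and let each of $\partial,\partial'$ stand for $\sigma\partial_t$ or $\partial_\eta$. Around a point of $\Omega$, take the disk of radius $d/2$ in the variable $t/\sigma$ or $\eta$. On this disk the function $d$ keeps at least half of its value. Cauchy's estimate gives
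$$|\partial w|\leq d^{-1/2},\qquad|\partial'\partial w|\leq2\sqrt2\,d^{-3/2}.$$
When we move from $\xi$ towards $0$ by a distance $s$, the function $d$ increases by $s$. Hence
$$|\partial Iw|\leq\int_0^1(d+s)^{-1/2}ds\leq2,\qquad
|\partial'\partial Iw|\leq2\sqrt2\int_0^\infty(d+s)^{-3/2}ds=4\sqrt2\,d^{-1/2}.$$

(ii) The map is bounded and injective. Given $h$ with $\|h\|\leq1$, put $h_0=h(t,\xi,0)$ and $q=(h-h_0)/\eta$. We must bound $\|h_0\|$ and $\|q\|$.

Since $d(t,\xi,0)\geq d(t,\xi,\eta)$, we have $\|h_0\|\leq1$. The maximum principle on the disk $|\eta|<2-|\xi|$ gives $|q|\leq2$. For $|\eta|\geq\frac12$, the formulas $q_t=(h-h_0)_t/\eta$ and $q_\eta=(h_\eta-q)/\eta$, together with $d\leq2$, give
$$\sigma|q_t|+|q_\eta|\leq12\,d^{-1/2}.$$
For $|\eta|<\frac12$ we apply the maximum principle to $q_t$ and $q_\eta$ on the disk $|\eta'|\leq\frac12$. On its boundary
$$d(t,\xi,\eta')\geq\min\left(d(t,\xi,\eta),\tfrac12\right)\geq\tfrac14\,d(t,\xi,\eta).$$
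The same estimate therefore holds with a larger constant. \qed

\noindent{\scshape Proof of Proposition~\ref{prop:HJ}.} We rescale so that the position is much smaller than the momentum:
$$x=\eps^2\xi,\quad P=\eps\eta,\quad\nu=\eps^3\mu,\quad u=\eps^3Iw,\quad G=1+\eps^2\gamma,$$
with unknowns $w\in\A$ and $\gamma\in\A_0$. Then
$$u_x=\eps w,\qquad u_P=\eps^2\partial_\eta Iw,\qquad u_t=\eps^3\partial_tIw.$$
Adding $1$ to both sides of \eqref{HJ} and dividing by $\eps^2$, we obtain the equation $\mathcal F=0$, where
\begin{align*}
\mathcal F(\eps,\mu,w,\gamma)={}&\eps\,\partial_tIw-\gamma\sqrt{1-\eps^2(\eta+w)^2}+\frac{1-\sqrt{1-\eps^2(\eta+w)^2}}{\eps^2}\\
&-\frac{1+H_{\eps^3\mu}\left(t,\eps^2(\xi+\partial_\eta Iw),\eps\eta\right)}{\eps^2}.
\end{align*}

We check that $\mathcal F$ is holomorphic near the origin of $\C\times\C^l\times\A\times\A_0$, with values in $\A$. Write
$$1+H_\nu=\sum H_{ij\kappa}(t)X^iP^j\nu^\kappa.$$
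Choose $\sigma$ so that $H_\nu$ is holomorphic and bounded for $|{\rm Im}\,t|<3\sigma$ and $(X,P,\nu)$ in a polydisk. Then $\|H_{ij\kappa}\|\leq C^{1+i+j+|\kappa|}$ for some $C$. The last fraction in $\mathcal F$ equals
$$\sum\eps^{2i+j+3|\kappa|-2}\,H_{ij\kappa}(t)\,(\xi+\partial_\eta Iw)^i\,\eta^j\mu^\kappa.$$
By \eqref{prepared}, the exponent of $\eps$ is positive in every nonzero term except $\eta^2/2$. By Lemma~\ref{lem:space}(i), the series converges normally in the algebra $\A$ for small $\eps$ and bounded $w,\mu$. The square roots are treated in the same way, using the binomial series.

For $\eps=0$ we find
$$\mathcal F(0,\mu,w,\gamma)=\eta w-\gamma+\tfrac12w^2.$$
This vanishes at $w=\gamma=0$, and its derivative there is invertible by Lemma~\ref{lem:space}(ii). The implicit function theorem gives a solution $(w,\gamma)$, holomorphic in $(\eps,\mu)$ and zero for $\eps=0$. By uniqueness it is real for real values of the variables. We fix $\eps>0$ so small that $\|w\|<1$ and $\eps^2\|\gamma\|<1$ for small $\mu$. Then $G>0$ and $u(t,0,P)=0$. Also $|u_{xP}(t,0,0)|=|w_\eta(t,0,0)|<1$, because $d=2$ at these points.

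\smallskip
We now take $\nu=0$ and compute the jets. The change \eqref{change} sends the trajectory $X=P=0$ to a trajectory of $H_G$ on which $x\equiv0$. The equations
$$\dot x=\frac{Gp}{\sqrt{1-p^2}},\qquad\dot p=G_x\sqrt{1-p^2}$$
give $p\equiv0$ and $G_x(t,0)=0$. Hence $u=O_2$, and \eqref{HJ} at $x=P=0$ gives $G(t,0)=1$. So $G$ has the form \eqref{fermi} and
$$u=\alpha(t)xP+\tfrac12\delta(t)x^2+O_3,\qquad|\alpha|<1.$$
The coefficient of $P^2$ in \eqref{HJ} gives $(1+\alpha)^2=1$, so $\alpha=0$. The coefficients of $xP$ and $x^2$ then give $\delta=\beta$ and $K=c-\beta^2-\dot\beta$.

Suppose finally that $H_0=H_{G_*}+O_{k+2}$. Then $\beta=0$, so $u=O_3$ and $G-G_*=O(x^3)$. Assume that for some $j$ with $3\leq j\leq k+1$ we have
$$u=u_j+O_{j+1},\qquad u_j=\sum_{i=1}^ja_i(t)x^iP^{j-i},\qquad G-G_*=b(t)x^j+O(x^{j+1}).$$
The terms of degree $j$ in \eqref{HJ} are
$$\left(\partial_t+P\partial_x-Kx\partial_P\right)u_j=b\,x^j.$$
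With $a_0=a_{-1}=0$, the coefficient of $x^{i-1}P^{j-i+1}$ reads
$$i\,a_i+\dot a_{i-1}-(j-i+2)K\,a_{i-2}=0,\qquad1\leq i\leq j.$$
Thus all the $a_i$ vanish, and then $b=0$. Induction on $j$ completes the proof. \qed

\noindent{\scshape Proof of Theorem~\ref{thm:main}.} Apply Proposition~\ref{prop:HJ} to the Hamiltonians given by Theorem~\ref{thm:ham}. The change \eqref{change} conjugates their return maps to those of the metrics \eqref{metric}. In cases (i) and (ii), the curvature is positive for $x=0$ and $\nu=0$, hence also for small $x$ and $\nu$. In case (iii), $u=O_{k+2}$, so that \eqref{change} is of the form $id+O_{k+1}$. \qed

\section{The obstruction in higher dimension}\label{sect:high}

To an analytic function $S(x,P)=O_3$ on $(\R^{2n},0)$ we associate the germ $f_S:(x,p)\mapsto(X,P)$ defined by
\begin{equation}
X=x+S_P(x,P),\qquad p=P+S_x(x,P).\label{fS}
\end{equation}
All analytic symplectic germs tangent to the identity are of this form. We choose the Taylor coefficients $s_\alpha$ of $S$, $|\alpha|\geq3$, independently and uniformly in $[-1,1]$. Every such series converges in the unit polydisk.

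\begin{theorem}\label{thm:obstruction}
Let $n\geq3$. For almost every $S$, the germ $f_S$ is not conjugate to the Poincar\'e map of any closed geodesic of any analytic Riemannian manifold of dimension $n+1$.
\end{theorem}

Let $s^N=(s_\alpha)_{3\leq|\alpha|\leq N+1}\in\R^{m_N}$, so that $m_N=O(N^{2n})$. We use the maximum norm on this space, and we put
$$\eps_N=\exp(-N^{11/10}).$$

\begin{lemma}\label{lem:approx}
Let $n\geq3$. There is a countable collection of sequences of polynomial maps $\Pi_N:\R^{m'_N}\to\R^{m_N}$ with the following properties.
\begin{description}
\item{(i)} For each sequence there are $c,C>0$ such that, for large $N$, $\deg\Pi_N\leq N^C$ and $m_N-m'_N\geq cN^{2n-1}$.
\item{(ii)} If $f_S$ is conjugate to the Poincar\'e map of a closed geodesic of an analytic metric, then for one of the sequences $s^N$ is within $\eps_N$ of the image of $\Pi_N$ for all large $N$.
\end{description}
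\end{lemma}

\pf We first parameterize the metrics. Follow the geodesic at constant speed for $t\in[0,1]$, and take Fermi coordinates $(t,x)\in\R\times\R^n$ along a parallel frame. The Poincar\'e map $F$ is the transit map from $t=0$ to $t=1$, followed by $(x,p)\mapsto(Qx,Qp)$ for some orthogonal matrix $Q$.

The matrix $g$ of the metric is holomorphic near the closure of $E\times\Delta$, where $E$ is the interior of an ellipse with foci $0,1$ and $\Delta$ is a polydisk centered at $0$. Countably many pairs $(E,\Delta)$ suffice, and we fix one. Let $\mathcal G$ be the Banach space of bounded holomorphic symmetric matrices on $E\times\Delta$ which equal a constant diagonal matrix up to $O(|x|^2)$. Our matrix $g$ belongs to $\mathcal G$. Truncating its Chebyshev expansion in $t$ and its Taylor expansion in $x$, we get real polynomials $g_L\in\mathcal G$ of degree at most $L$ in each variable with
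$$\|g-g_L\|\leq C_1e^{-c_1L}.$$
The constants $c_i,C_i>0$ may depend on $g$, $S$ and the conjugacy, but not on $L$ or $N$.

For complex data near $(g,Q)$ in $\mathcal G\times\C^{n\times n}$, the axis $x=p=0$ is still a solution of the geodesic equations. By holomorphic dependence of solutions on parameters, $F$ is a bounded holomorphic function of these data on some ball. It takes values in the bounded holomorphic maps on a fixed neighborhood of $0$ which vanish at $0$.

The real data under consideration are limits of polynomials, so they form a separable set. They are therefore covered by the concentric balls of half radius of countably many such balls. We construct one sequence $\Pi_N$ for each ball. Let $F_L$ be the Taylor polynomial of degree $L$ of the function $(g,Q)\mapsto F$ at the center. If $(g,Q)$ is in the open ball of half radius, then for large $L$
\begin{equation}
|F-F_L(g_L,Q)|\leq C_2e^{-c_2L}\label{approxF}
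\end{equation}
on a fixed complex neighborhood of $0$. We take $L=\lceil N^{6/5}\rceil$.

\smallskip
We next parameterize the conjugacies. Suppose that $f_S=h^{-1}\circ F\circ h$, and write $h=B\circ f_T$ with $B$ linear and $T=O_3$ analytic. Let $T_N$ be the Taylor polynomial of $T$ of degree $N$. Then $f_{T_N}=f_T\circ(id+O_N)$. A map $id+O_N$ commutes with $f_S=id+O_2$ up to $O_{N+1}$. Hence $f_S$ has the same $N$-jet as
$$f_{T_N}^{-1}\circ B^{-1}\circ F\circ B\circ f_{T_N}.$$
The terms of degree $N+1$ of $T$ are thus not needed. The maps $f_{T_N}^{\pm1}$ are uniformly bounded on a fixed complex neighborhood of $0$. By \eqref{approxF} and Cauchy's estimates, the coefficients of the $N$-jets of $f_S$ and of
\begin{equation}
f_{T_N}^{-1}\circ B^{-1}\circ F_L(g_L,Q)\circ B\circ f_{T_N}\label{composite}
\end{equation}
differ by at most $C_3^Ne^{-c_2L}$.

\smallskip
To recover $s^N$ from an $N$-jet fixing $0$, we replace its linear part by the identity and solve for $X$ and $p$ as series in $(x,P)$. We then divide the part of degree $j$ of
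$$x\cdot(p-P)+P\cdot(X-x)$$
by $j$, for $3\leq j\leq N+1$. By \eqref{fS} and Euler's identity, this operation $\Sigma_N$ sends the $N$-jet of $f_S$ to $s^N$. It is defined on all $N$-jets fixing $0$, symplectic or not. It is polynomial, and its degree is at most $N$ by homogeneity under dilations of the variables.

By the implicit function theorem, the partial inversion above is a Lipschitz operation on holomorphic maps close to $f_S$, from a small fixed ball to a smaller one. Apply it to $f_S$ and to the sum of $f_S$ and the difference of the two $N$-jets. Cauchy's estimates show that $\Sigma_N$ sends the $N$-jet of \eqref{composite} to a point within $C_4^Ne^{-c_2L}$ of $s^N$. This is less than $\eps_N$ for large $N$.

\smallskip
We define $\Pi_N$ by applying $\Sigma_N$ to the $N$-jet of \eqref{composite}. Its variables are the coefficients of $g_L$ and $T_N$ and the entries of $Q$, $B$ and $B^{-1}$, all regarded as independent. This proves (ii).

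The $N$-jets of $f_{T_N}^{\pm1}$ are polynomials of degree at most $N$ in $T_N$, again by homogeneity. So $\deg\Pi_N\leq N^C$. Since the monomials of degree $N+1$ are missing from $T_N$,
$$m_N-m'_N=\binom{N+2n}{2n-1}-O(L^{n+1}).$$
For $n\geq3$ we have $\frac65(n+1)<2n-1$, and (i) follows. \qed

\noindent{\scshape Proof of Theorem~\ref{thm:obstruction}.} Warren's theorem \cite{Wr} states that $M\geq m'$ real polynomials of degree at most $D$ in $m'$ variables take at most $(4eDM/m')^{m'}$ patterns of nonzero signs. Replacing each polynomial $q$ by the pair $q\pm\delta$, with $\delta$ small, we get the bound $(8eDM/m')^{m'}$ when zeros are allowed.

Fix a sequence $\Pi_N$ from Lemma~\ref{lem:approx}. Cut $[-2,2]^{m_N}$ by a grid of mesh $\eps_N$, which uses at most $5m_N/\eps_N$ hyperplanes. Apply Warren's bound to their equations composed with $\Pi_N$. We find that the image of $\Pi_N$ meets at most $(N^{C'}/\eps_N)^{m'_N}$ cells, for some $C'$. The $\eps_N$-neighborhood of a cell has volume at most $(3\eps_N)^{m_N}$. So the probability that $s^N$ is within $\eps_N$ of the image is at most
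$$(3N^{C'})^{m_N}\,\eps_N^{\,m_N-m'_N}\leq\exp\left(O(N^{2n}\log N)-cN^{2n+1/10}\right).$$
This tends to $0$. The set of $S$ for which the approximation holds for all large $N$ is therefore null. As there are countably many sequences, Lemma~\ref{lem:approx}(ii) gives the theorem. \qed

\section{Examples}\label{sect:ex}

\subsection{Reeb flows}

The realization can be made to respect time as well as orbits. The next statement applies in particular to analytic Finsler metrics on surfaces.

\begin{theorem}
Let $\lambda$ be an analytic contact form on a $3$-manifold and $\Gamma$ a closed Reeb orbit. There is an analytic diffeomorphism from a neighborhood of $\Gamma$ into the unit cotangent bundle of an analytic Riemannian annulus of positive curvature, which pulls back the Liouville form to $\lambda$. In particular it conjugates the Reeb flow to the geodesic flow.
\end{theorem}

\pf Scaling the form and the metric, we may assume that $\Gamma$ has minimal period $1$. Choose an analytic map $t$ from a tubular neighborhood of $\Gamma$ to $\T$ which restricts to the time on $\Gamma$. The return map to $t=0$ preserves $d\lambda$. We realize it by Theorem~\ref{thm:main}(i).

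Extend the conjugacy along trajectories, preserving $t$. We get an analytic diffeomorphism $\Psi$ near $\Gamma$. It satisfies $\Psi^*d\lambda_G=d\lambda$, since these closed forms have the same kernel and agree on $t=0$. The closed form $\Psi^*\lambda_G-\lambda$ has integral $0$ on $\Gamma$, so it equals $d\chi$ for an analytic function $\chi$.

The forms $\lambda_s=\lambda+s\,d\chi$, $0\leq s\leq1$, are positive on the tangent to $\Gamma$, and hence are contact forms near $\Gamma$. Let $R_s$ be their Reeb fields and put $Y_s=-\chi R_s$. Then $L_{Y_s}\lambda_s=-d\chi$. As $Y_s$ is tangent to $\Gamma$, its flow $\phi_s$ is defined near $\Gamma$ up to $s=1$, and $\phi_s^*\lambda_s=\lambda$. The required map is $\Psi\circ\phi_1$. \qed

\subsection{Convex surfaces and planar potentials}

\begin{theorem}\label{thm:concrete}
Every germ of analytic area-preserving diffeomorphism of $(\R^2,0)$ is conjugate to the Poincar\'e map
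\begin{description}
\item{(i)} of a round circle which is a geodesic of an analytic band of positive curvature in $\R^3$;
\item{(ii)} of a circular orbit, within its energy level, of an equation $\ddot q=-\nabla U(q)$, where $U$ is analytic near this circle in $\R^2$.
\end{description}
\end{theorem}

\pf Let $g$ be the metric of Theorem~\ref{thm:main}(i).

(i) Following Janet \cite{J}, we solve for $\mathbf r(t,x)\in\R^3$ the system
$$\mathbf r_{xx}\cdot\mathbf r_x=0,\qquad\mathbf r_{xx}\cdot\mathbf r_t=0,\qquad
\mathbf r_{xx}\cdot\mathbf r_{tt}=|\mathbf r_{tx}|^2-\tfrac12(G^2)_{xx}.$$
We take for $\mathbf r(t,0)$ a horizontal circle of length $1$ with unit speed, and for $\mathbf r_x(t,0)$ the vertical unit vector. The vectors $\mathbf r_x,\mathbf r_t,\mathbf r_{tt}$ are independent at $x=0$. The Cauchy--Kovalevskaya theorem gives a unique analytic solution, which is periodic in $t$.

The first two equations yield $|\mathbf r_x|=1$ and $\mathbf r_x\cdot\mathbf r_t=0$. The last two yield $(|\mathbf r_t|^2-G^2)_{xx}=0$, with zero initial data by \eqref{fermi}. Thus $\mathbf r$ is isometric, and it is an embedding for small $x$.

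(ii) Give the annulus the complex structure of $g$. The analytic function $e^{2\pi it}$ on the curve $x=0$ extends to a conformal map $q$ onto a neighborhood of the unit circle. Write $g=-2U(q)|dq|^2$. The energy level $\frac12|p|^2+U(q)=0$ is the unit cotangent bundle of $g$. The two systems therefore have the same trajectories on it. \qed

\subsection{Stability and the Birkhoff normal form}

Call a fixed point or a closed orbit \emph{irrationally elliptic} if its multipliers are $e^{\pm2\pi i\omega}$ with $\omega\in\R\setminus\mathbb Q$. Birkhoff asked whether such orbits are always stable in analytic systems with two degrees of freedom. The first part of the next corollary shows that the answer remains negative for geodesics and for potentials.

\begin{corollary}
In each of the two classes of Theorem~\ref{thm:concrete}:
\begin{description}
\item{(i)} there is an irrationally elliptic closed orbit which is orbitally unstable within its energy level;
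\item{(ii)} for each irrational $\omega$, the Birkhoff normal forms which occur are exactly those of analytic area-preserving germs. They include divergent series, and all convergent series with this frequency.
\end{description}
\end{corollary}

\pf By \cite[Theorem A]{Be}, there is an analytic symplectomorphism of the sphere with a Lyapunov unstable irrationally elliptic fixed point. By \cite[Main Theorem 1]{Kr}, for each irrational $\omega$ there is an analytic area-preserving germ with this frequency and a divergent normal form. A convergent normal form is itself an analytic germ. Instability and the normal form are invariant under conjugacy, so Theorem~\ref{thm:concrete} applies. \qed

\subsection{The case of dimension three}

When $n=2$, the count of Lemma~\ref{lem:approx} saves about $N^3$ parameters on the conjugacy, while the metric uses at least as many. Our argument then gives no conclusion. We expect the following, for which we have no proof.

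\begin{conjecture}
Some analytic symplectic germ of $(\R^4,0)$ is not conjugate to the Poincar\'e map of any closed geodesic of an analytic Riemannian $3$-manifold.
\end{conjecture}

\begin{thebibliography}{99}

\bibitem{Be} P. Berger, \emph{Analytic pseudo-rotations II: a principle for spheres, disks and annuli}, arXiv:2402.15303.

\bibitem{Bi} G. D. Birkhoff, \emph{Dynamical systems}, Amer. Math. Soc. Colloq. Publ. 9, 1927.

\bibitem{Ca} H. Cartan, \emph{Vari\'et\'es analytiques r\'eelles et vari\'et\'es analytiques complexes}, Bull. Soc. Math. France 85 (1957), 77--99.

\bibitem{Cl1} A. Clarke, \emph{Generic properties of geodesic flows on analytic hypersurfaces of Euclidean space}, Discrete Contin. Dyn. Syst. 42 (2022).

\bibitem{Cl2} A. Clarke, \emph{On the richness of dynamics of geodesic flows on nearly round spheres}, arXiv:2612.33427.

\bibitem{CK} L. Corsi and V. Kaloshin, \emph{A locally integrable non-separable analytic geodesic flow}, arXiv:1803.01222.

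\bibitem{G} H. Grauert, \emph{On Levi's problem and the imbedding of real-analytic manifolds}, Ann. of Math. 68 (1958), 460--472.

\bibitem{J} M. Janet, \emph{Sur la possibilit\'e de plonger un espace riemannien donn\'e dans un espace euclidien}, Ann. Soc. Polon. Math. 5 (1926), 38--43.

\bibitem{KT} W. Klingenberg and F. Takens, \emph{Generic properties of geodesic flows}, Math. Ann. 197 (1972), 323--334.

\bibitem{Kr} R. Krikorian, \emph{On the divergence of Birkhoff normal forms}, Publ. Math. IH\'ES 135 (2022), 1--181; arXiv:1906.01096.

\bibitem{KP} S. Kuksin and J. P\"oschel, \emph{On the inclusion of analytic symplectic maps in analytic Hamiltonian flows and its applications}, in Seminar on Dynamical Systems, Birkh\"auser, 1994, 96--116.

\bibitem{L} F. Loray, \emph{A preparation theorem for codimension-one foliations}, Ann. of Math. 163 (2006), 709--722.

\bibitem{PL} \emph{Positive Liouville entropy near the round two-sphere}, preprint, arXiv:2612.10547.

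\bibitem{T} D. Treschev, \emph{Billiard map and rigid rotation}, Physica D 255 (2013), 31--34.

\bibitem{Wl} W. Walter, \emph{An elementary proof of the Cauchy--Kowalevsky theorem}, Amer. Math. Monthly 92 (1985), 115--126.

\bibitem{Wr} H. E. Warren, \emph{Lower bounds for approximation by nonlinear manifolds}, Trans. Amer. Math. Soc. 133 (1968), 167--178.

\end{thebibliography}

\end{document}
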